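\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bP}{\mathbf P}
\newcommand{\bT}{\mathbf T}
\newcommand{\bB}{\mathbf B}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Stab}{Stab}

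\begin{document}

\title[Multiplicities of level one cusp forms]{Stable traces, codes, and multiplicities of level one cusp forms for $F_4$, $E_7$ and $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study cuspidal automorphic representations of level one for the split adjoint groups of type $F_4$, $E_7$ and $E_8$ over a totally real field. Multiplicity one is shown to fail, even for representations which have regular weight and are tempered and generic at every place. Over $\Q(\sqrt{1155})$, and over infinitely many other real quadratic fields, we find infinitely many such representations with multiplicity at least $2$, $4$ and $256$, respectively. The main tool is an inequality between the stable traces of a split group and those of its split endoscopic groups.
\end{abstract}

\maketitle

\section*{Introduction}

A classical Hecke eigenform of level one is determined, up to a scalar, by its Hecke eigenvalues. In this paper we take up the corresponding question for split exceptional groups over a totally real field. We consider the cusp forms for which a positive answer might seem most likely, namely those which are unramified at every finite place, tempered and generic at every place, and in the discrete series of regular weight at infinity. For $F_4$, $E_7$ and $E_8$ the answer turns out to be negative.

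Let $F$ be a number field with adele ring $\A$, and let $\bG$ be a split reductive group over $F$ with dual group $\hat G$. For an irreducible representation $\pi$ of $\bG(\A)$, we write $m(\pi)$ for its multiplicity in the discrete spectrum. Cuspidal representations of $GL_n$ have multiplicity one \cite{shalika}. Blasius \cite{blasius} found that this fails for $SL_n$ when $n\geq3$, and Lapid \cite{lapid} studied these multiplicities further. For classical groups and their similitude groups there are the multiplicity formulas of Arthur \cite{arthur-book} and Xu \cite{xu}. From these, Ta\"\i bi \cite{taibi} and Atobe \cite{atobe} obtained multiplicity one theorems for Siegel eigenforms of level one, and Kret and Shin \cite{kret-shin} obtained one for cohomological representations of $GSp_{2n}$ with a Steinberg component.

Arthur's conjectures \cite{arthur-conj} allow two sources of higher multiplicity. First, a single global parameter may have a non-abelian component group. This accounts for the non-tempered representations of $G_2$ with large multiplicity found by Gan, Gurevich and Jiang \cite{ggj}. It cannot happen when the infinitesimal character is regular, since the centralizer of the parameter then lies in a torus. Second, inequivalent global parameters may be equivalent at every place. Larsen \cite{larsen1,larsen2} examined the group theory behind this. He showed that element-conjugate homomorphisms into $G_2$ are conjugate, while this is false for the other exceptional groups. Further results are due to Wang \cite{wang}, Yu \cite{yu}, and Chenevier and Gan \cite{chenevier-gan}. To turn such homomorphisms into a multiplicity, one has to construct automorphic representations, and also to distinguish several copies of the same one. For $F_4$, $E_7$ and $E_8$ over a number field we have no multiplicity formula to appeal to, and we have not found an example of the second kind in the literature.

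Our main result gives such examples at level one (cf.\ Theorem \ref{main}). Suppose $F$ is totally real and has a CM extension which is unramified at all finite places, with Galois group $(\Z/2\Z)^4$. The field $\Q(\sqrt{1155})$ is an example. Let $\bG$ be split adjoint of type $F_4$, $E_7$ or $E_8$. Then $\bG(\A)$ has infinitely many cuspidal representations $\pi$ of the kind described in the first paragraph with
\[
m(\pi)\geq 2,\qquad m(\pi)\geq4,\qquad m(\pi)\geq256,
\]
respectively. The result is unconditional. It implies that these groups have cuspidal subrepresentations of level one which are generic at every place, but on which every nondegenerate Whittaker coefficient vanishes (cf.\ Corollary \ref{whittaker}). Of the two remaining split exceptional groups, $E_6$ has no real discrete series, and for $G_2$ Larsen's theorem leads one to expect no examples. We prove only lower bounds for $m(\pi)$, and our method says nothing about level one over $\Q$.

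The proof has two steps. The first compares $\bG$ with a split group $\bJ$ whose dual is a subgroup of maximal rank in $\hat G$. We show that the multiplicity on $\bG$ of the generic member of a discrete series packet is at least the average multiplicity in the corresponding packet on $\bJ$ (cf.\ Theorem \ref{comparison}). The group $\bJ$ need not be endoscopic for $\bG$. We reach it through a chain of endoscopic groups, about whose spectra we need to know only that multiplicities are nonnegative. Separating the endoscopic terms by varying one local component within its packet is an idea of Labesse and Langlands \cite{ll}, and we treat several real forms together, as in \cite{arthur-K}. At a few finite places we use functions supported on regular split classes, like the elementary functions of Labesse \cite{labesse}. These remove the non-split endoscopic groups, and leave only the regular elliptic part of the trace formula to be stabilized.

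The second step produces multiplicities on $\bJ$. We take $\bJ$ isogenous to a product of copies of $PGL_2$ and $PGSp_4$, so that the isogeny is described by a binary code. We then twist induced cusp forms on the factors by quadratic characters whose effect on $\bJ$ is trivial at each place, but not globally. This is in the spirit of \cite{blasius,lapid}, and the group theoretic phenomenon for quotients of products of $SU(2)$ appears in \cite{yu}. The number of copies is computed from the relative position of two codes. For $E_8$ these are two extended Hamming codes.

In Section 1 we fix notation and state the results on endoscopy which we use. In Section 2 we choose test functions and compute their transfers. In Section 3 we prove the inequality between stable traces and compare $\bG$ with $\bJ$. In Section 4 we construct the cusp forms on $\bJ$ and derive the multiplicities for the exceptional groups.

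\section{Preliminaries}

Let $F\neq\Q$ be a totally real field. The letter $v$ denotes a real place of $F$, and $w$ a finite place, with ring of integers $\cO_w$ and uniformizer $\varpi_w$. We fix one real place $v_0$. Let $\bG$ be a split adjoint simple group over $F$, with a split maximal torus $\bT$ contained in a Borel subgroup $\bB$. We assume that the Weyl group $W$ contains $-1$. The dual group $\hat G$ is simply connected. We identify $X^*(\bT)=X_*(\hat T)$ and $X_*(\bT)=X^*(\hat T)$, and we set
\[
S=\{s\in\hat T\mid s^2=1\}.
\]

Consider the connected reductive subgroups $\hat H$ of $\hat G$ which contain $\hat T$ and whose Weyl group $W_H$ contains $-1$. There are finitely many. Each is semisimple, and its center $Z_H$ lies in $S$. We let $\bH$ be the Chevalley group with maximal torus $\bT$ which is dual to $\hat H$, and we let $\cH$ be the set of groups so obtained. For each $\bH\in\cH$ we fix a pinning over $\Z$, with Borel subgroup $\bB_H\supset\bT$ whose positive coroots are positive for $\bG$. Together with a nontrivial character of $\A/F$, this gives a Whittaker datum. For $s\in\hat T$ we let $\bH_s$ be the split group dual to $Z_{\hat H}(s)^\circ$. It is an endoscopic group for $\bH$, with the obvious embedding of $L$-groups. Note that $\bH_s\in\cH$ if and only if $-1\in W_{H_s}$, and that this forces $s\in S$.

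We regard test functions as measures. We use the Whittaker normalization of transfer factors \cite[\S5.3]{ks}, extended to pure inner forms as in \cite{adams-kaletha}. For a split endoscopic group of $\bH$ the $\varepsilon$-factor in this normalization is $1$, so we get the factor $\Delta_0$ which \cite{ls} attaches to the pinning. For a pure inner form over $F$, the product of the local factors is the canonical adelic factor (\cite[\S6.4]{ls}, \cite[\S4.4]{kaletha}). Conventions which differ by $s\mapsto s^{-1}$ give the same result below, since only elements of $S$ will contribute. Transfers exist by \cite{shelstad82,waldspurger97,waldspurger06,ngo}.

Let $\rho_H$ be half the sum of the positive roots of $\bH\in\cH$. If $n\in\hat H$ represents $-1\in W_H$, then $n^2=(2\rho_H)(-1)$. As $(tn)^2=n^2$ for $t\in\hat T$, this element does not depend on $\bH$. Hence
\begin{equation}\label{rho}
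\rho_H+X^*(\bT)=\rho_G+X^*(\bT).
\end{equation}
We call an element $\lambda$ of this coset a {\bf regular weight} if $|\langle\lambda,\check\alpha\rangle|\geq2$ for every root $\alpha$ of $\bG$. This condition is $W$-invariant. It implies, for every $\bH\in\cH$, that $\lambda$ is the infinitesimal character of an algebraic representation of $\bH$ with regular highest weight. We let $\varphi_\lambda:W_\R\to\hat H$ be the discrete parameter given by $x\mapsto(x/\bar x)^\lambda$ on $\C^\times$ and by $j\mapsto n$. Its centralizer is $S$.

The following is due to Langlands and Shelstad \cite{shelstad79,shelstad82,shelstad08}. For (i) and (ii) in terms of pure inner forms see \cite{adams-kaletha}, together with \cite[Theorem 1.2]{kottwitz}.

\begin{theorem}\label{real}
Let $\bH\in\cH$ and let $\lambda$ be a regular weight. Let $z$ run over the image of $H^1(\R,\bH_{sc})$ in $H^1(\R,\bH)$, and let $\bH^z$ be the corresponding pure inner form.
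\begin{enumerate}[(i)]
\item The discrete series representations with infinitesimal character $\lambda$ of all the groups $\bH^z(\R)$ are indexed by the characters $\kappa$ of $S/Z_H$. We denote them by $\pi^H_\kappa(\lambda)$. The member $\pi^H_1(\lambda)$ is a generic representation of the split group.
\item Suppose $\bH_s\in\cH$, and $f'$ is a transfer to $\bH_s(\R)$ of a function $f$ on $\bH^z(\R)$. Then the stable character of $\bH_s(\R)$ attached to $\varphi_\lambda$ takes the value
\[
\sum_\kappa\kappa(s)\tr\pi^H_\kappa(\lambda)(f)
\]
at $f'$. The sum is over those $\kappa$ which belong to $z$.
\item Let $f'$ be a transfer of $f$ to any split endoscopic group, and let $\varphi'$ be a tempered parameter of that group. The value at $f'$ of the stable character of $\varphi'$ is a linear combination of the traces of $f$ on the packet of $\bH^z(\R)$ determined by $\varphi'$. These values determine the stable orbital integrals of $f'$.
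\end{enumerate}
\end{theorem}

Suppose $\kappa$ belongs to $z$. By \cite[Theorems 6.4 and 6.6]{pr}, there is a cocycle over $F$ with values in $\bH_{sc}$ which gives $z$ at $v_0$ and is trivial at all other places. We fix one, trivial if $z$ is, and write $\bH^\kappa$ for the resulting pure inner form over $F$. Away from $v_0$ we identify the adelic points of $\bH^\kappa$ with those of $\bH$ by trivializing the cocycle. The product formula for Kottwitz signs shows that the sign of $\bH^z$ is $1$, which is why it does not appear in (ii).

We let $f^H_\kappa(\lambda)$ be a pseudo-coefficient of $\pi^H_\kappa(\lambda)$ \cite{clozel-delorme}. It is a cuspidal function. Its trace is $1$ on $\pi^H_\kappa(\lambda)$, and $0$ on every other irreducible tempered representation and on every irreducible representation with a different infinitesimal character.

\begin{lemma}\label{unitary}
If $\pi$ is irreducible and unitary, and $\tr\pi(f^H_\kappa(\lambda))\neq0$, then $\pi\simeq\pi^H_\kappa(\lambda)$.
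\end{lemma}

\begin{proof}
The infinitesimal character of $\pi$ is $\lambda$. By Salamanca-Riba \cite{salamanca}, the constituents of $\pi$ on the identity component are modules $A_{\mathfrak q}(\mu)$, where $\mu$ is an extreme weight of the algebraic representation with infinitesimal character $\lambda$. The weight $\mu$ is regular and is orthogonal to the roots of the Levi factor of $\mathfrak q$. Thus $\mathfrak q$ is a Borel subalgebra, and $\pi$ is tempered.
\end{proof}

For a test function $f$ on the adelic points of a semisimple group over $F$, we set
\[
T_e(f)=\sum_\gamma\vol(\bT_\gamma(F)\backslash\bT_\gamma(\A))\,O_\gamma(f),\qquad SO(f)=\sum_\gamma SO_\gamma(f).
\]
The first sum is over the conjugacy classes of strongly regular elliptic rational elements, and the second, for a quasi-split group, is over their stable classes. The centralizers $\bT_\gamma$ carry their Tamagawa measures. The stabilization of $T_e$ (\cite{langlands}, \cite[Theorem 6.4.C]{ks}) says that, for $f$ on $\bH^\kappa(\A)$,
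\begin{equation}\label{stabilization}
T_e(f)=\sum_{\mathfrak e}\frac{|Z_H|}{|\Out(\mathfrak e)|}\,SO(f^{\mathfrak e}).
\end{equation}
Here $\mathfrak e$ runs over the classes of elliptic endoscopic data, $f^{\mathfrak e}$ is a transfer of $f$, and only elements which are strongly regular for $\bH$ are counted on the right. We have used that the Tamagawa number of $\bH$ is $|Z_H|$. The Tamagawa number of the endoscopic group cancels. A non-split datum may require an auxiliary extension, but all we need about its term is that it vanishes when one of the local transfers does.

Since $\bH$ is split, a locally trivial cocycle with values in $Z_H$ is trivial. Thus a datum $\mathfrak e$ amounts to an element $s\in\hat T$ and a homomorphism $\Gal(\bar F/F)\to\pi_0(Z_{\hat H}(s))$, up to conjugation and multiplication of $s$ by $Z_H$. This component group is a subquotient of $W$, and it acts faithfully by outer automorphisms on $Z_{\hat H}(s)^\circ$. So the field cut out by the homomorphism is the splitting field of the endoscopic group, and its degree is at most $|W|$.

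\section{Test functions and their transfers}

For $t\in\hat T$, let $\chi_t$ be the unramified character of $\bT(F_w)$ with $\chi_t(\xi(\varpi_w))=\xi(t)$ for $\xi\in X_*(\bT)$. Let $I_H(t)$ be the representation of $\bH(F_w)$ obtained from $\chi_t$ by normalized induction. If $\pi$ is a representation of $\bH(F_w)$ of finite length, we let $\Exp(\pi)$ be the multiset of those $t$ for which $\chi_t$ is a composition factor of the normalized Jacquet module of $\pi$ along $\bB_H$. Thus $\Exp(I_H(t))=\{ut\mid u\in W_H\}$. If $\pi$ is irreducible and $t\in\Exp(\pi)$, then $\pi$ is a subquotient of $I_H(t)$, and so has an Iwahori fixed vector. We call $t$ {\bf unitary} if $\chi_t$ is. We recall a known fact.

\begin{lemma}\label{irreducible}
For a split adjoint group, the representation induced from a unitary unramified character $\chi_t$ is irreducible. It is tempered and generic.
\end{lemma}

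\begin{proof}
The dual group is simply connected, so the centralizer of $t$ is connected by Steinberg's theorem. Hence the stabilizer of $t$ in the Weyl group is generated by the reflections in those $\alpha$ with $\check\alpha(t)=1$. These are the roots for which the rank one Plancherel measure vanishes at $\chi_t$. So the Knapp--Stein $R$-group is trivial, and the induced representation is irreducible \cite{keys}. A full unitary principal series is tempered and has a Whittaker functional.
\end{proof}

We fix a nonempty finite set $\Sigma$ of finite places with the following properties.
\begin{enumerate}[(a)]
\item If $F'\neq F$ is a Galois extension of $F$ of degree at most $|W|$ which is unramified at all finite places, then some $w\in\Sigma$ does not split completely in $F'$.
\item For $w\notin\Sigma$, the fundamental lemma for the spherical Hecke algebra holds for every pair $(\bH,\bH_s)$ of members of $\cH$.
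\end{enumerate}
There are finitely many fields $F'$, so (a) can be arranged by the Chebotarev density theorem. We can arrange (b) by \cite{hales,waldspurger06,ngo}.

Let $\Lambda\subset X_*(\bT)$ be the set of cocharacters which are strictly dominant for $\bG$. We regard them as functions on $\hat T$. A {\bf test datum} is a family $a=(a_w)$, with $a_w\in\Lambda$ for $w\in\Sigma$, with $a_w\in\C[\hat T]^W$ for $w\notin\Sigma$, and with $a_w=1$ for almost all $w$. For each $\bH\in\cH$ we attach to $a$ a function $f^H_a=\bigotimes_wf^H_{a,w}$ on the finite adelic points of $\bH$.

If $w\notin\Sigma$, we let $f^H_{a,w}$ be the $\bH(\cO_w)$-spherical function with Satake transform $a_w$. If $w\in\Sigma$ and $a_w=\xi$, we set
\[
U_\xi=\coprod_{u\in W}(u\xi)(\varpi_w)\bT(\cO_w).
\]
This is a compact open $W$-stable subset of $\bT(F_w)$. Its elements are strongly regular for $\bG$, and hence for $\bH$. We may therefore choose $f^H_{a,w}$, supported on the conjugates of $U_\xi$, so that
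\begin{equation}\label{elementary}
|D_H(\gamma)|^{1/2}O_\gamma(f^H_{a,w})=1\qquad\text{for }\gamma\in U_\xi.
\end{equation}
Here $D_H$ is the Weyl discriminant, and $\bT(\cO_w)$ has volume $1$. We let $W^H$ be the set of $u\in W$ for which $u\Lambda$ is dominant for $\bH$. It is a set of representatives for $W_H\backslash W$.

\begin{lemma}\label{traces}
Let $w\in\Sigma$, and let $\pi$ be a representation of $\bH(F_w)$ of finite length. Then
\[
\tr\pi(f^H_{a,w})=\sum_{u\in W^H}\ \sum_{t\in\Exp(\pi)}a_w(u^{-1}t).
\]
In particular, $\tr I_H(t)(f^H_{a,w})=\sum_{u\in W}a_w(ut)$.
\end{lemma}

\begin{proof}
Write $\xi=a_w$ and let $\Theta_\pi$ be the character of $\pi$. By the Weyl integration formula and \eqref{elementary}, the trace is
\[
\frac1{|W_H|}\int_{U_\xi}|D_H(\gamma)|^{1/2}\Theta_\pi(\gamma)\,d\gamma
=\sum_{u\in W^H}\int_{(u\xi)(\varpi_w)\bT(\cO_w)}|D_H(\gamma)|^{1/2}\Theta_\pi(\gamma)\,d\gamma.
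\]
On these cosets every positive root of $\bH$ has absolute value less than $1$. By Casselman's theorem \cite{casselman}, the integrand is then the character of the normalized Jacquet module. Integration over $\bT(\cO_w)$ removes the ramified composition factors, and a factor $\chi_t$ contributes $(u\xi)(t)=\xi(u^{-1}t)$.
\end{proof}

\begin{lemma}\label{finite transfer}
Let $\bH\in\cH$.
\begin{enumerate}[(i)]
\item If $\bH_s\in\cH$, then $f^{H_s}_a$ is a transfer of $f^H_a$.
\item If an endoscopic group $\bH'$ of $\bH$ is not split over $F$, then the transfer of $f^H_{a,w}$ to $\bH'$ vanishes for some $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $w\notin\Sigma$, statement (i) is the fundamental lemma. Let $w\in\Sigma$. Both functions are supported on classes which meet $\bT(F_w)$, and for these classes stable conjugacy is conjugacy. On the split torus we may take trivial $\chi$-data, and all the cohomological terms in the transfer factor are trivial. So the transfer factor is $|D_H|^{1/2}|D_{H_s}|^{-1/2}$, and (i) follows from \eqref{elementary}.

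For (ii), let $F'$ be the splitting field of $\bH'$, and suppose that no local transfer vanishes. A spherical function has zero transfer to a ramified endoscopic group \cite[Proposition 7.5]{kottwitz}. Thus $F'$ is unramified at each $w\notin\Sigma$. If $w\in\Sigma$, then some element of $\bH'(F_w)$ matches a strongly regular element of $\bT(F_w)$. Its centralizer is a split maximal torus of $\bH'$ over $F_w$, so $w$ splits completely in $F'$. Hence $F'$ is unramified at all finite places, and property (a) of $\Sigma$ gives $F'=F$.
\end{proof}

We now turn to the real places.

\begin{lemma}\label{real transfer}
Let $\bH\in\cH$, let $s\in\hat T$, and let $\lambda$ be a regular weight. The transfer of $f^H_\kappa(\lambda)$ to $\bH_s(\R)$ vanishes unless $\bH_s\in\cH$. In that case it may be taken to be
\[
\sum_{u\in W_{H_s}\backslash W_H}\kappa(u^{-1}s)\,f^{H_s}_1(u\lambda).
\]
\end{lemma}

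\begin{proof}
Let $f'$ be a transfer, and let $\varphi'$ be a tempered parameter for $\bH_s$. By Theorem \ref{real}(iii), the stable character of $\varphi'$ vanishes at $f'$ unless $\varphi'$ is conjugate in $\hat H$ to $\varphi_\lambda$. Suppose it is. Conjugating in $\hat H_s$, we may assume $\varphi'(\C^\times)\subset\hat T$. Then $\varphi'(x)=(x/\bar x)^{u\lambda}$ for some $u\in W_H$. Since $u\lambda$ is regular, $\varphi'(j)$ normalizes $\hat T$ and acts by $-1$. Thus $\bH_s\in\cH$ and $\varphi'=\varphi_{u\lambda}$. The classes of these parameters for $\bH_s$ correspond to the cosets $W_{H_s}u$.

The pair $(s,\varphi_{u\lambda})$ is conjugate in $\hat H$ to $(u^{-1}s,\varphi_\lambda)$. By Theorem \ref{real}(ii), the stable character of $\varphi_{u\lambda}$ takes the value $\kappa(u^{-1}s)$ at $f'$. So $f'$ and the displayed function have the same stable tempered characters, and hence the same stable orbital integrals.
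\end{proof}

\section{Stable traces for split groups}

From now on $\lambda=(\lambda_v)$ denotes a family of regular weights, one for each real place.

By an {\bf eigensystem} we mean a family $t=(t_w)$, with $t_w\in\hat T$ for $w\in\Sigma$ and $t_w\in\hat T/W$ for $w\notin\Sigma$. We set $a(t)=\prod_wa_w(t_w)$. The test data form a semigroup under multiplication of functions, and $a\mapsto a(t)$ is a nonzero character of this semigroup. Since $\Lambda$ generates $X_*(\bT)$, distinct eigensystems give distinct characters, and these are linearly independent. For two functions $M$ and $M'$ of the test datum, we write $M\geq M'$ if
\[
M(a)-M'(a)=\sum_tc_t\,a(t)
\]
for all $a$, where the sum is finite and each $c_t\geq0$.

Let $\bH\in\cH$, and let $\kappa$ be a character of $S/Z_H$. We define two functions of $a$. The first is
\[
M^H_\kappa(\lambda)(a)=\sum_\pi m(\pi)\prod_w\tr\pi_w(f^H_{a,w}).
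\]
Here $\pi$ runs over the representations in the discrete spectrum of $\bH^\kappa$ with $\pi_{v_0}=\pi^H_\kappa(\lambda_{v_0})$ and with $\pi_v=\pi^H_1(\lambda_v)$ for $v\neq v_0$. The second is the stable trace
\[
\cS_H(\lambda)(a)=SO\Big(\bigotimes_vf^H_1(\lambda_v)\otimes f^H_a\Big).
\]

\begin{lemma}\label{simple}
We have $M^H_\kappa(\lambda)\geq0$. Moreover $M^H_\kappa(\lambda)(a)=T_e(f)$, where $f$ is the function on $\bH^\kappa(\A)$ given by
\[
f=f^H_\kappa(\lambda_{v_0})\otimes\bigotimes_{v\neq v_0}f^H_1(\lambda_v)\otimes f^H_a.
\]
\end{lemma}

\begin{proof}
A representation $\pi$ which contributes for some $a$ is spherical outside $\Sigma$, and has Iwahori fixed vectors at $\Sigma$ by Lemma \ref{traces}. Its archimedean component is prescribed. So there are finitely many such $\pi$, each of finite multiplicity. The first claim now follows from Lemma \ref{traces}.

Since $F\neq\Q$, the function $f$ is cuspidal at two places. By \cite[Theorem 7.1]{arthur-inv}, the invariant trace formula for $f$ equates the discrete part of the spectral side with a linear combination of invariant orbital integrals. At the places of $\Sigma$ the function $f$ is supported on strongly regular elements. The coefficient of a strongly regular class is the volume appearing in $T_e$ if the class is elliptic, and is zero otherwise \cite[Theorem 8.2]{arthur-orbits}. So the geometric side is $T_e(f)$.

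The discrete part is the trace on the discrete spectrum, plus terms attached to proper Levi subgroups. These terms are combinations of characters of constituents of representations induced from data fixed by a nontrivial element of the relative Weyl group. Such representations have singular infinitesimal character (cf.\ \cite[\S3]{arthur-L2}), so the terms vanish at $f$. By Lemma \ref{unitary}, the trace of $f$ on the discrete spectrum is $M^H_\kappa(\lambda)(a)$.
\end{proof}

For $s\in S$ we set $N^H_s(\lambda)=0$ if $\bH_s\notin\cH$. Otherwise we set
\begin{equation}\label{N}
N^H_s(\lambda)=\sum_u\cS_{H_s}(u\lambda),
\end{equation}
where $u=(u_v)$ runs over the families with $u_{v_0}=1$ and $u_v\in W_{H_s}\backslash W_H$ for $v\neq v_0$, and $u\lambda=(u_v\lambda_v)$. Note that $N^H_s(\lambda)$ depends only on $sZ_H$, and that $N^H_1(\lambda)=\cS_H(\lambda)$.

\begin{proposition}\label{fourier}
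For every character $\kappa$ of $S/Z_H$ we have
\[
M^H_\kappa(\lambda)=\sum_{s\in S}\kappa(s)N^H_s(\lambda).
\]
\end{proposition}

\begin{proof}
We apply \eqref{stabilization} to the function $f$ of Lemma \ref{simple}. By Lemma \ref{finite transfer}(ii), only split data contribute. The split elliptic data correspond to the orbits of $W_H\times Z_H$ on the set of $\sigma\in\hat T$ for which $\bH_\sigma$ is semisimple. If $\mathfrak e$ corresponds to $\sigma$, then
\[
\Out(\mathfrak e)=\{u\in W_H\mid u\sigma\in\sigma Z_H\}/W_{H_\sigma}.
\]
So the orbit of $\sigma$ has $|Z_H|\,[W_H:W_{H_\sigma}]\,|\Out(\mathfrak e)|^{-1}$ elements, and \eqref{stabilization} becomes
\[
T_e(f)=\sum_\sigma[W_H:W_{H_\sigma}]^{-1}SO(f^{H_\sigma}).
\]
The transfers are given by Lemmas \ref{finite transfer}(i) and \ref{real transfer}. Because of their support at $\Sigma$, the regularity condition in \eqref{stabilization} holds automatically. We obtain
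\[
M^H_\kappa(\lambda)=\sum_{\substack{\sigma\in S\\ \bH_\sigma\in\cH}}[W_H:W_{H_\sigma}]^{-1}\sum_u\kappa(u_{v_0}^{-1}\sigma)\,\cS_{H_\sigma}(u\lambda),
\]
where now every $u_v$, including $u_{v_0}$, runs over $W_{H_\sigma}\backslash W_H$.

Put $s=u_{v_0}^{-1}\sigma$. The element $u_{v_0}^{-1}$ induces an isomorphism $\bH_\sigma\simeq\bH_s$. The Satake transforms $a_w$ and the sets $U_\xi$ are $W$-invariant, so $\cS_{H_\sigma}(u\lambda)=\cS_{H_s}(u_{v_0}^{-1}u\lambda)$. Thus the sum over the $u_v$ with $v\neq v_0$ is $\kappa(s)N^H_s(\lambda)$. Each $s$ arises from exactly $[W_H:W_{H_s}]$ pairs $(\sigma,W_{H_\sigma}u_{v_0})$, and the formula follows.
\end{proof}

\begin{corollary}\label{monotone}
For every $\bH\in\cH$ we have
\begin{equation}\label{average}
\cS_H(\lambda)=\frac1{|S|}\sum_\kappa M^H_\kappa(\lambda)\geq0.
\end{equation}
If $\bH_s\in\cH$, then $\cS_H(\lambda)\geq N^H_s(\lambda)\geq\cS_{H_s}(\lambda)$.
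\end{corollary}

\begin{proof}
Fourier inversion on $S/Z_H$ gives $|S|N^H_s(\lambda)=\sum_\kappa\kappa(s)M^H_\kappa(\lambda)$. Taking $s=1$ and using Lemma \ref{simple}, we get \eqref{average}. Since $\kappa(s)=\pm1$, we also get
\[
\cS_H(\lambda)-N^H_s(\lambda)=\frac1{|S|}\sum_\kappa(1-\kappa(s))M^H_\kappa(\lambda)\geq0.
\]
Finally, \eqref{average} for the group $\bH_s$ shows that every term of \eqref{N} is $\geq0$, and one of these terms is $\cS_{H_s}(\lambda)$.
\end{proof}

\begin{theorem}\label{comparison}
For every $\bJ\in\cH$ we have
\[
M^G_1(\lambda)\geq\frac1{|S/Z_J|}\sum_\kappa M^J_\kappa(\lambda),
\]
where $\kappa$ runs over the characters of $S/Z_J$.
\end{theorem}

\begin{proof}
We first show that $\cS_H(\lambda)\geq\cS_J(\lambda)$ whenever $\bH\in\cH$ and $\hat H\supset\hat J$, by induction on $\dim\hat H$. By the theorem of Borel and de Siebenthal \cite{bds}, $\hat J$ is the identity component of the centralizer of $Z_J$ in $\hat G$. So, if $\hat H\neq\hat J$, some $s\in Z_J$ is not central in $\hat H$. Then $\hat J\subset\hat H_s\subsetneq\hat H$, and $\bH_s\in\cH$ because $-1\in W_J$. Corollary \ref{monotone} and the induction hypothesis give $\cS_H(\lambda)\geq\cS_{H_s}(\lambda)\geq\cS_J(\lambda)$.

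Now apply Proposition \ref{fourier} to $\bG$ with $\kappa=1$. All of its terms are $\geq0$, and therefore
\[
M^G_1(\lambda)\geq\sum_{s\in Z_J}N^G_s(\lambda)\geq\sum_{s\in Z_J}\cS_{G_s}(\lambda)\geq|Z_J|\,\cS_J(\lambda).
\]
The result follows from \eqref{average} for $\bJ$.
\end{proof}

\section{Codes and multiplicities for exceptional groups}

In this section $\bG$ is of type $F_4$, $E_7$ or $E_8$. We choose $\bJ$, and bound the right hand side of Theorem \ref{comparison} from below.

\subsection{Subgroups and codes}

Our group $\hat J$ will have simply connected cover
\[
\hat P=Sp_{2n_1}(\C)\times\dots\times Sp_{2n_r}(\C),\qquad n_i\in\{1,2\}.
\]
In particular $-1\in W_J$. We identify both the center of $\hat P$ and its character group with $\F_2^r$, using the dot product. The restrictions to this center of the elements of $X^*(\hat T)$ form a linear code $C\subset\F_2^r$, and $\hat J=\hat P/C^\perp$. We also choose a second code $\Gamma\subset\F_2^r$, which will serve as a Galois group. We identify a word with its support.

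For $F_4$ we have $X^*(\hat T)=\Z^4\cup(\frac12+\Z)^4$. We let $\hat J$ have the roots $\pm e_1$, $\pm e_2$, $\pm e_1\pm e_2$ and $\pm e_3\pm e_4$. Then $r=3$ and $(n_1,n_2,n_3)=(2,1,1)$. A weight $(x_1,\dots,x_4)$ gives the word $(2x_1,\,x_3-x_4,\,x_3+x_4)$ modulo $2$. So $C=\{000,011,101,110\}$. We take $\Gamma=C$.

For $E_7$ and $E_8$ we let $\hat J$ be of type $A_1^r$, with $r=7$ and $r=8$, respectively. Recall from \cite[Chapters 4 and 5]{conway-sloane} that the weight lattice of $E_r$ is
\[
\{2^{-1/2}x\mid x\in\Z^r,\ x\bmod2\in C\},
\]
where $C$ is the Hamming code for $r=7$ and the extended Hamming code for $r=8$. The roots of $\hat J$ are the vectors $\pm\sqrt2\,e_i$. For $r=7$ we index the coordinates by $\Z/7\Z$. We let $C$ be spanned by the translates of $\{0,1,3\}$, and $\Gamma$ by the translates of $\{0,2,3\}$. Each of these codes consists of the empty word, the full word, the seven lines of a Fano plane, and their complements. The two planes have no line in common. For $r=8$ we extend both codes by a parity coordinate $\infty$.

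In all three cases $\Gamma$ contains the word $\iota=\{i\mid n_i=1\}$, and no coordinate vanishes on $\Gamma$.

Let $\cB$ be the space of bilinear forms $b:\Gamma\times C\to\F_2$ such that $b(g,x)=0$ whenever $g$ and $x$ are disjoint. It contains the subspace $\cB_0$ of forms
\[
b_y(g,x)=\sum_iy_ig_ix_i,\qquad y\in\F_2^r.
\]
We set $e=[\cB:\cB_0]$.

\begin{lemma}\label{codes}
The map $y\mapsto b_y$ is injective. We have $e\geq2$, $4$, $256$ for $F_4$, $E_7$, $E_8$, respectively.
\end{lemma}

\begin{proof}
The first claim says that the intersections $g\cap x$ span $\F_2^r$. For $F_4$, each singleton is the intersection of two words of weight two. For $E_7$ we have $\{0,2,3\}\cap\{1,2,4\}=\{2\}$, and translation gives the other singletons. For $E_8$, the intersection of $\{0,2,3,\infty\}$ with the complement of $\{0,1,3,\infty\}$ is $\{2\}$. Its translates and the full word span $\F_2^8$. Thus $\dim\cB_0=r$.

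Next we count the disjoint pairs $(g,x)$ of nonzero words. For $F_4$ there are none, so $\dim\cB=4$ and $e=2$. For $E_8$, the words of such a pair would be complementary of weight four. Then $g$ would lie in both codes, and the two planes would share a line. So again there are none, $\dim\cB=16$, and $e=2^8$. For $E_7$, complementary pairs are excluded in the same way, so $g$ and $x$ are both lines. The complement of $g$ has four points, and contains at most one line of $C$, since two lines cover five points. So there are at most seven pairs. Hence $\dim\cB\geq16-7=9$ and $e\geq4$.
\end{proof}

\subsection{Cusp forms on the factors}

Let $\bP=\bP_1\times\dots\times\bP_r$ be the split group dual to $\hat P$. Thus $\bP_i=PGL_2$ if $n_i=1$, and $\bP_i=PGSp_4$ if $n_i=2$. Let $p:\bJ\to\bP$ be the isogeny dual to $\hat P\to\hat J$.

We assume that $F$ has a CM extension $L$ which is Galois over $F$, is unramified at all finite places, and has group isomorphic to $\Gamma$. We identify $\Gal(L/F)$ with $\Gamma$ so that complex conjugation corresponds to $\iota$. The $i$th coordinate of $\Gamma$ defines a quadratic extension $K_i$ of $F$, with idele class character $\eta_i$. The field $K_i$ is CM if $n_i=1$, and totally real if $n_i=2$.

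Let $\ell=\sum n_i$ be the rank of $\bG$. The cocharacter lattice of the diagonal torus of $\hat P$ is a sublattice $\Z^\ell$ of $X^*(\bT)$, and $\rho_J\in(\frac12+\Z)^\ell$. We take each $\lambda_v$ in $(\frac12+\Z)^\ell$, with positive coordinates. It then lies in the coset \eqref{rho}. We write $\lambda_{i,v}\in(\frac12+\Z)^{n_i}$ for its component in the $i$th factor.

\begin{lemma}\label{factors}
There are infinitely many families $\lambda$ of regular weights for which one can find, for each $i$, unitary diagonal elements $t_{i,w}\in Sp_{2n_i}(\C)$ with the following properties.
\begin{enumerate}[(i)]
\item For every choice of discrete series representations $\Pi_v$ of $\bP_i(\R)$ with infinitesimal characters $\lambda_{i,v}$, the representation $\bigotimes_v\Pi_v\otimes\bigotimes_wI_{P_i}(t_{i,w})$ is cuspidal automorphic.
\item If $w$ is inert in $K_i$, then $t_{i,w}$ is conjugate to $-t_{i,w}$.
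\item If $\eta$ is an idele class character with $\eta^2=1$, and $\eta(\varpi_w)t_{i,w}$ is conjugate to $t_{i,w}$ for almost all $w$, then $\eta=1$ or $\eta=\eta_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $i$ and write $K=K_i$. First suppose $n_i=1$, and choose an identification $K_v=\C$ for each $v$. We define a character $\tau$ of the open subgroup $U=\A^\times K_\infty^\times\hat\cO_K^\times$ of $\A_K^\times$. We let it be $\eta_i$ on $\A^\times$, trivial on $\hat\cO_K^\times$, and $x\mapsto(x/|x|)^{2\lambda_{i,v}}$ on $K_v^\times$. These conditions are compatible, since $2\lambda_{i,v}$ is odd, and $\eta_i$ is unramified at the finite places and is the sign character at the real places.

The map $x\mapsto x/\bar x$ identifies $(U\cap K^\times)/F^\times$ with a finite cyclic group of roots of unity, and $\tau$ induces a character of this group. Increasing one $\lambda_{i,v}$ by $1$ multiplies that character by a faithful one. Hence $\tau$ is trivial on $U\cap K^\times$ for all $(\lambda_{i,v})_v$ in a coset of a sublattice of finite index. For such weights we extend $\tau$ to a unitary Hecke character of $K$. It is unramified at all finite places, and is not Galois invariant. By \cite[\S12]{jl} it induces a cuspidal representation of $GL_2(\A)$, whose central character is $\eta_i\cdot\tau|_{\A^\times}=1$. This representation is unramified and tempered at each $w$, and at $v$ it is the unique discrete series of $PGL_2(\R)$ with infinitesimal character $\lambda_{i,v}$. We let the $t_{i,w}$ be its Satake parameters.

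Now suppose $n_i=2$, and that the two coordinates of each $\lambda_{i,v}$ are distinct. Consider the cuspidal representations $\tau$ of $PGL_2(\A_K)$ which are unramified at all finite places, and whose components at the two places over $v$ are the discrete series given by these two coordinates. We count them on the quaternion algebra over $K$ ramified exactly at infinity, which exists since $[K:\Q]$ is even. By \cite{jl}, their number is $\sum_j\dim V^{\Delta_j}$. Here $V$ is the representation of $SO(3)^{[K:\Q]}$ given by the weights, and the $\Delta_j$ are finitely many finite subgroups, each projecting injectively to every factor. A nontrivial element of $\Delta_j$ has bounded trace on $V$, so this number tends to infinity with the weights.

If such a $\tau$ is isomorphic to its twist by a nontrivial character, then it is induced from an unramified Hecke character of one of the finitely many quadratic extensions of $K$ unramified at all finite places. The weights leave a bounded number of choices for the infinity type, and hence for the character. So, for large weights, we may choose $\tau$ with no nontrivial self-twist. It is tempered \cite{blasius-ram}, and its weights show that it is not Galois invariant.

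For such $\tau$, Roberts \cite[Theorem 8.6]{roberts} proves that every member of the global packet of $PGSp_4$ attached to the parameter induced from $\tau$ is cuspidal automorphic. At $v$ the local packet consists of the two discrete series with infinitesimal character $\lambda_{i,v}$, which are the theta lifts from $GO(4)$ and $GO(2,2)$ (cf.\ \cite{harris-kudla}). At $w$ the induced parameter is unramified and bounded, and the packet consists of the corresponding principal series \cite[\S4]{jlr}. We let $t_{i,w}$ be its Satake parameter.

In both cases we have (i). The local parameters are induced from $K$, which gives (ii). Let $\eta$ be as in (iii), let $\eta_K$ be its composite with the norm from $K$, and let $\tau'$ be the Galois conjugate of $\tau$. Restricting the local parameters to $K$, we see that $\tau\boxplus\tau'$ and its twist by $\eta_K$ agree at almost all places. By \cite{jacquet-shalika}, $\tau\otimes\eta_K$ is isomorphic to $\tau$ or to $\tau'$. The archimedean components exclude the second possibility. So $\eta_K=1$, and (iii) holds.

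Thus the construction works for all $\lambda$ with large coordinates in a certain coset of a lattice of full rank, provided the $\lambda_v$ are regular weights. Regularity excludes only the finitely many strips $|\langle\lambda_v,\check\alpha\rangle|<2$, so infinitely many $\lambda$ remain.
\end{proof}

\subsection{Twisting and restriction}

We fix $\lambda$ and the $t_{i,w}$ as in Lemma \ref{factors}. We write $\tilde t_w=(t_{1,w},\dots,t_{r,w})\in\hat P$, and we let $t_w$ be its image in $\hat T$.

The determinant on $PGL_2$ and the similitude character on $PGSp_4$ give a surjection $\nu:\bP(\A)\to(\A^\times/\A^{\times2})^r$. A continuous homomorphism $\omega:\Gal(\bar F/F)\to\F_2^r$ is the same as an $r$-tuple $(\omega_i)$ of idele class characters of order at most two. Through $\nu$ it defines a character of $\bP(F)\backslash\bP(\A)$, which we also call $\omega$. If $\omega$ is unramified at $w$, then twisting by $\omega$ multiplies Satake parameters by the central element $\omega(\Fr_w)$ of $\hat P$.

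For each $b\in\cB$ we choose a linear map $\omega_b:\Gamma\to\F_2^r$ with $b(g,x)=\omega_b(g)\cdot x$ for $g\in\Gamma$ and $x\in C$. It is unramified at every finite place.

\begin{lemma}\label{local}
For every $b\in\cB$ and every $w$, the image of $\omega_b(\Fr_w)\tilde t_w$ in $\hat T$ is conjugate to $t_w$ under $W_J$.
\end{lemma}

\begin{proof}
Let $g=\Fr_w\in\Gamma$. The linear form $x\mapsto b(g,x)$ on $C$ vanishes on the words disjoint from $g$, so it depends only on $x\cap g$. It is therefore given by $x\mapsto y\cdot x$, for some word $y\subset g$. Then $\omega_b(g)-y\in C^\perp$, so $\omega_b(g)$ and $y$ have the same image in $\hat T$. If $i\in y$, then $w$ is inert in $K_i$. By Lemma \ref{factors}(ii), $y\tilde t_w$ is conjugate to $\tilde t_w$ in $\hat P$.
\end{proof}

Choose a set $\mathcal R$ of representatives for $\cB/\cB_0$. Consider the representations of $\bP(\A)$ which have the component $I_P(\tilde t_w)$ at each $w$, and a discrete series component with infinitesimal character $\lambda_v$ at each $v$. By Lemma \ref{factors}(i), each has a realization in the space of smooth cusp forms. We choose one realization for each, and let $V_0$ be their direct sum. We set
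\[
V_{\mathcal R}=\sum_{b\in\mathcal R}\omega_bV_0.
\]
The next argument is of the kind used for restriction to derived groups in \cite{ll,labesse-schwermer}.

\begin{lemma}\label{restriction}
The sum defining $V_{\mathcal R}$ is orthogonal. The map $\phi\mapsto\phi\circ p$ is, up to a positive constant, an isometry of $V_{\mathcal R}$ into $L^2(\bJ(F)\backslash\bJ(\A))$.
\end{lemma}

\begin{proof}
The kernel of $p$ is $(\F_2^r/C)\otimes\mu_2$, and the connecting map in Galois cohomology is $\nu$ taken modulo $C$. Hence
\[
Y=\bP(\A)/\bP(F)p(\bJ(\A))\simeq(\A^\times/F^\times\A^{\times2})\otimes(\F_2^r/C).
\]
This is a compact abelian group. Its characters are the $\omega$ with values in $C^\perp$.

Let $\omega$ be a character of $Y$, and let $b,b'\in\mathcal R$. We claim that $\omega\omega_bV_0$ is orthogonal to $\omega_{b'}V_0$ unless $b=b'$ and $\omega=1$. Suppose they are not orthogonal. Then they have the same Satake parameters at almost all places. By Lemma \ref{factors}(iii) there is a $y\in\F_2^r$ such that the $i$th component of $\omega\omega_b\omega_{b'}$ is $\eta_i^{y_i}$ for every $i$. So $\omega$ factors through $\Gamma$. Taking the dot product with the elements of $C$, we get $b+b'=b_y$. Thus $b=b'$ and $b_y=0$. By Lemma \ref{codes} we have $y=0$, and so $\omega=1$. This proves the claim, and with it the first statement.

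For $\phi\in V_{\mathcal R}$ and $g\in\bP(\A)$, set
\[
\beta(g)=\int_{\bJ(F)\backslash\bJ(\A)}|\phi(p(h)g)|^2\,dh.
\]
Cusp forms are bounded, so $\beta$ is continuous. It is left invariant under $p(\bJ(\A))$. It is also left invariant under $\bP(F)$, which acts on $\bJ(F)\backslash\bJ(\A)$ by conjugation and preserves the measure. So $\beta$ is a function on $Y$. By uniqueness of the invariant measure on $\bP(F)\backslash\bP(\A)$, there is a constant $c>0$, independent of $\phi$ and $\omega$, such that
\[
\int_Y\beta(g)\omega(g)\,dg=c\,\langle\omega\phi,\phi\rangle,
\]
where $Y$ has volume $1$. By the claim, this vanishes for $\omega\neq1$. Therefore $\beta$ is constant, and $\beta(1)=c\,\langle\phi,\phi\rangle$.
\end{proof}

We define a function of the test datum by
\[
\Theta(a)=\prod_{w\in\Sigma}\Big(\sum_{u\in W}a_w(ut_w)\Big)\prod_{w\notin\Sigma}a_w(t_w).
\]

\begin{proposition}\label{base}
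For every character $\kappa$ of $S/Z_J$ we have $M^J_\kappa(\lambda)\geq e\,\Theta$.
\end{proposition}

\begin{proof}
The group $\bJ_{sc}$ is a product of split symplectic groups, so $H^1(\R,\bJ_{sc})$ is trivial. Thus $\bJ^\kappa=\bJ$ for all $\kappa$.

Fix $b\in\mathcal R$, and regard $\omega_bV_0$ as a representation of $\bJ(\A)$ through $p$. It is a tensor product of local representations. At $v$ it is the pullback of the sum of all the discrete series of $\bP(\R)$ with infinitesimal character $\lambda_v$, since twisting permutes these. Now $\lambda_v-\rho_J$ is a character of the maximal torus of $\bP$. So each discrete series of $\bJ(\R)$ with infinitesimal character $\lambda_v$ factors through $p(\bJ(\R))$, which has finite index in $\bP(\R)$. By Frobenius reciprocity it occurs in this pullback.

At $w$ we get the pullback of $I_P(\omega_b(\Fr_w)\tilde t_w)$. This is a full unitary principal series of $\bJ(F_w)$, and by Lemma \ref{local} it is isomorphic to $I_J(t_w)$. Let $I_J(t_w)^0$ denote its spherical summand. Then the completion of $\omega_bV_0$ contains
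\[
\pi^J_\kappa(\lambda_{v_0})\otimes\bigotimes_{v\neq v_0}\pi^J_1(\lambda_v)\otimes\bigotimes_{w\in\Sigma}I_J(t_w)\otimes\bigotimes_{w\notin\Sigma}I_J(t_w)^0.
\]
This is a finite sum of irreducible representations, and it does not depend on $b$. By Lemma \ref{restriction}, the discrete spectrum of $\bJ$ contains $e$ orthogonal copies of it. By Lemma \ref{traces}, each copy contributes $\Theta$ to $M^J_\kappa(\lambda)$, and the rest of the spectrum contributes a function $\geq0$.
\end{proof}

\subsection{The multiplicities}

We can now combine the two steps.

\begin{theorem}\label{main}
Let $\bG$ be the split adjoint group of type $F_4$, $E_7$ or $E_8$ over a totally real field $F$. Suppose $F$ has a CM extension which is unramified at all finite places and is Galois over $F$, with group $(\Z/2\Z)^2$ in type $F_4$ and $(\Z/2\Z)^4$ in types $E_7$ and $E_8$. Then there are infinitely many cuspidal automorphic representations $\pi$ of $\bG(\A)$ with the following properties.
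\begin{enumerate}[(i)]
\item At every finite place, $\pi_w$ is unramified, tempered and generic.
\item At every real place, $\pi_v$ is a generic discrete series representation of regular weight.
\item The multiplicity of $\pi$ in the space of cusp forms is at least $2$ in type $F_4$, at least $4$ in type $E_7$, and at least $256$ in type $E_8$.
\end{enumerate}
\end{theorem}

\begin{proof}
The hypothesis implies $F\neq\Q$. With $\lambda$ and $t_w$ as above, set
\[
\pi=\bigotimes_v\pi^G_1(\lambda_v)\otimes\bigotimes_wI_G(t_w).
\]
By Lemma \ref{irreducible} and Theorem \ref{real}(i), $\pi$ is irreducible and satisfies (i) and (ii). Theorem \ref{comparison} and Proposition \ref{base} give $M^G_1(\lambda)\geq e\,\Theta$. We compare the coefficients of the eigensystem $(t_w)$ on the two sides.

Its coefficient in $\Theta$ is $k=\prod_{w\in\Sigma}|\Stab_W(t_w)|$. Suppose $\pi'$ contributes to its coefficient in $M^G_1(\lambda)$. Then $\pi'_w$ is spherical with Satake parameter $t_w$ for $w\notin\Sigma$. By Lemma \ref{traces}, $t_w\in\Exp(\pi'_w)$ for $w\in\Sigma$. In both cases $\pi'_w$ is a subquotient of the irreducible representation $I_G(t_w)$, so $\pi'=\pi$. The coefficient is therefore $k\,m(\pi)$, and we get $m(\pi)\geq e$.

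Since the archimedean component of $\pi$ is tempered, every copy of $\pi$ in the discrete spectrum is cuspidal \cite{wallach}. So (iii) follows from Lemma \ref{codes}. Varying $\lambda$ gives infinitely many $\pi$.
\end{proof}

\begin{corollary}\label{quadratic}
The conclusion of Theorem \ref{main} holds, for all three groups, over every real quadratic field whose discriminant is a product of at least five prime discriminants, not all positive. In particular it holds over $\Q(\sqrt{1155})$.
\end{corollary}

\begin{proof}
The genus field is generated by the square roots of the prime discriminants. It is unramified over $F$ at all finite places, and its Galois group over $F$ is an elementary $2$-group of rank at least four. It is abelian over $\Q$ and is not real. We take for $L$ a subfield of degree $16$ over $F$ which is not real, or one of degree $4$ in type $F_4$. The discriminant of $\Q(\sqrt{1155})$ is $(-4)(-3)(5)(-7)(-11)$.
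\end{proof}

\begin{corollary}\label{whittaker}
Let $\pi$ be as in Theorem \ref{main}. Although each local component of $\pi$ is generic, $\pi$ has a realization in the space of cusp forms on which every nondegenerate Whittaker coefficient vanishes identically.
\end{corollary}

\begin{proof}
Let $\mathbf U$ be the unipotent radical of $\bB$, and fix a nondegenerate character $\psi$ of $\mathbf U(F)\backslash\mathbf U(\A)$. Taking the $\psi$-Whittaker coefficient defines a linear map from the space of intertwining operators of $\pi$ into the cusp forms to the space of $\psi$-Whittaker functionals on $\pi$. The first space has dimension at least two, and the second has dimension at most one \cite{shalika}. So some nonzero operator lies in the kernel. Since $\bG$ is adjoint, all nondegenerate characters are conjugate to $\psi$ under $\bT(F)$, and the image of this operator is the required realization.
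\end{proof}

\end{document}
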